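# Every top-dimensional face of the Thurston norm ball is represented by a pseudo-Anosov flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a top-dimensional face of the Thurston norm ball of a closed oriented hyperbolic 3-manifold. We construct a quasigeodesic pseudo-Anosov flow whose almost transverse surfaces are, up to isotopy, exactly the taut surfaces with class in the cone over $F$. This extends Fried's theorem from fibered faces to all top-dimensional faces. The flow is assembled from semiflows on the guts of $F$. The proof does not use the Gabai–Mosher construction.

## 1. Introduction

Throughout, $M$ is a closed, connected, oriented hyperbolic 3-manifold, and $x$ is the Thurston norm on $H_2(M;\mathbb R)=H^1(M;\mathbb R)$. Surfaces are embedded and cooriented. A closed surface is *taut* if it is norm-minimizing and no nonempty union of its components is null-homologous. It is *almost transverse* to a pseudo-Anosov flow $\varphi$ if it is positively transverse to a dynamic blowup of $\varphi$. Let $C_\varphi$ be the cone of classes that are nonnegative on all closed orbits. The flow *represents* a closed face $F$ of the norm ball if $C_\varphi=\operatorname{cone}(F)$.

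**Previous results.** Fried [Fr] proved that every fibered face is represented by a suspension flow. Mosher [Mo1] proved that $C_\varphi$ is the cone over a face when $\varphi$ has no perfect fits, and gave a pseudo-Anosov flow that represents no face. For flows without perfect fits, Landry [La] and Landry–Minsky–Taylor [LMT] showed that every taut surface with class in $C_\varphi$ is almost transverse up to isotopy. Under the same hypothesis, Huang [Hu] showed that $\varphi$ induces canonical semiflows on the guts of Agol and Zhang [AZ].

Outside the fibered case, these results start from a flow. Whether a given non-fibered face is represented by any flow is a question that goes back to Mosher, and is recorded as open in [Pa, Question 1].

Gabai and Mosher [Mo2] outlined a construction of a pseudo-Anosov flow almost transverse to a given finite depth foliation. That account was never completed; see [FL, §1] and the program of Landry and Tsang [LT]. Even granting it, one obtains a flow for one class at a time, with no guarantee that its cone fills a face.

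**New results.**

**Theorem A.** *Let $F$ be a closed top-dimensional face of the Thurston norm ball of $M$. There is a quasigeodesic pseudo-Anosov flow $\varphi$ on $M$ such that:*

1. *$C_\varphi=\operatorname{cone}(F)$;*
2. *a closed surface is isotopic to one almost transverse to $\varphi$ if and only if it is taut and its class lies in $\operatorname{cone}(F)$.*

**Corollary B.** *There are finitely many quasigeodesic pseudo-Anosov flows on $M$, one for each top-dimensional face, such that every taut surface is almost transverse to one of them up to isotopy. For each such face, a single veering triangulation relatively carries all the taut surfaces in its cone.*

In particular, we obtain a complete proof of the statement, announced by Gabai and Mosher, that $M$ has a pseudo-Anosov flow whenever $b_1(M)>0$. We make no claim about representing lower-dimensional faces exactly, or about transversality to foliations.

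One ingredient is of independent interest. For quasigeodesic flows it replaces the isotopy condition of [LMT, Theorem B] by a condition at infinity.

**Theorem C.** *Let $\varphi$ be a quasigeodesic pseudo-Anosov flow on $M$, and let $T$ be a taut surface with no fiber component. Suppose that no lifted orbit runs from the open disc at infinity on the positive side of a lift of $T$ to the open disc on its negative side. Then $T$ is isotopic to a surface almost transverse to $\varphi$.*

**Outline.** We replace the acylindrical parts of the guts by books of $I$-bundles. The resulting auxiliary manifold has a pseudo-Anosov flow without perfect fits, to which all the surfaces of the face are almost transverse. We then put the guts back, with semiflows obtained by induction, in such a way that the flow is quasigeodesic. A theorem of Frankel and Landry [FL] makes it pseudo-Anosov.

Using their theorem in place of the Gabai–Mosher construction is suggested in [FL, §1]. Proposition 4.1 is modelled on Fenley–Mosher [FM]. The twisted double in §7 comes from [LMT3]. The use of shadows to straighten product regions follows [Hu] and [HT].

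## 2. Results used

### Geometry

Let $\Sigma$ be taut with no fiber component. Its components are quasi-Fuchsian. A *lift* $\tilde\Sigma$ is a component of its preimage in $\mathbb H^3$. The limit circle $\Lambda(\tilde\Sigma)$ divides $S^2_\infty$ into open discs $\Omega_\pm(\tilde\Sigma)$.

The lifts are locally finite and uniformly quasiconvex. Hence a lift far from a basepoint cuts off a set of small visual diameter. Also, there is $k_0$ such that no point of $S^2_\infty$ lies on more than $k_0$ limit circles; we call this *finite height*. We also use that $\Lambda(H)\cap\Lambda(K)=\Lambda(H\cap K)$ for quasiconvex subgroups.

### Flows

Flows are continuous and nonsingular. Parametrizations play no role, so we glue flows as oriented one-dimensional foliations.

A quasigeodesic flow $\psi$ has continuous endpoint maps $\eta_\pm$ from its orbit space to $S^2_\infty$. Let $D(\psi)$ be the set of pairs $(\eta_-,\eta_+)$ realized by lifted orbits.

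**(F1)** [FL, Theorem 1.1] If $\psi$ is a quasigeodesic flow on $M$, there are a quasigeodesic pseudo-Anosov flow $\varphi$ and a surjection from a closed $\psi$-invariant set onto $M$, homotopic to the inclusion, that takes oriented $\psi$-orbits to oriented $\varphi$-orbits. In particular $D(\varphi)\subset D(\psi)$.

**(F2)** [Mo1] A pseudo-Anosov flow $\varphi$ on $M$ is transitive, and $x$ is linear on $C_\varphi$. Almost transverse surfaces are taut and have class in $C_\varphi$.

**(F3)** [Fe16], [Mo1], [LMT, Theorem A and Remark 3.9] Suppose no closed orbit of $\varphi$ is freely homotopic to the inverse of a closed orbit, multiples allowed. Then $\varphi$ has no perfect fits, and:

- each nontrivial element of $\pi_1M$ fixes at most one point of the orbit space;
- $C_\varphi$ is the cone over a closed face;
- every taut surface with class in $C_\varphi$ is almost transverse up to isotopy.

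This applies to suspension flows, which are also quasigeodesic.

**(F4)** [LMT, Theorem E], [LMT2] A transitive pseudo-Anosov flow has a veering triangulation $\tau$ of the complement of finitely many closed orbits. Its 2-skeleton is a cooriented branched surface. The lifted tetrahedra $v$ correspond equivariantly to open rectangles $Q_v$ in the orbit space. If $w$ lies directly above $v$, then every stable leaf meeting $Q_w$ meets $Q_v$, and every unstable leaf meeting $Q_v$ meets $Q_w$.

A surface is *relatively carried* if it is carried outside tubes around the removed orbits, and meets the tubes in meridian discs and $\pi_1$-injective annuli. Up to isotopy, a surface is relatively carried if and only if it is almost transverse.

**(F5)** [Fe09, §4], [LMT, §7]; see [Hu, §3.2]. Let $\Sigma$ be transverse to a blowup $\varphi^\sharp$. We always take the blowup to be minimal, so every blown annulus meets $\Sigma$. A lift $\tilde\Sigma$ projects homeomorphically onto an open subset $U(\tilde\Sigma)$ of the orbit space, called its *shadow*.

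Each frontier component of a shadow is a properly embedded line in a stable or unstable leaf. Each stable or unstable leaf meets the shadow in a connected set. Here a blown-up tree belongs to both of the leaves through it. Leaf stabilizers are trivial or cyclic.

### Sutured manifolds

We write $M\backslash S$ for $M$ cut along $S$, and $\oplus$ for oriented cut-and-paste. Flows enter a sutured manifold through $R_-$ and leave through $R_+$.

The *guts* of a taut sutured manifold are the non-product pieces left after decomposing along a maximal family of product annuli and discs. They are *reduced*, meaning that they contain no essential product annuli or discs.

**(S1)** [Ga, §§3, 5], [FK, §3] A closed surface $S\subset M$ is taut if and only if $M\backslash S$ is taut. If the result of a decomposition is taut, so is the original. Decomposing along product annuli or discs affects neither tautness nor guts. If closed surfaces $R,S$ meet in essential curves, then decomposing $M\backslash R$ along $S$ gives the same result as decomposing $M\backslash(R\oplus S)$ along product annuli.

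**(S2)** [Ga, Theorem 3.13 and §4], [FK, Theorem 3.5] A taut sutured manifold $G$ with nonempty boundary and $H_2(G,\partial G)\ne0$ has a taut decomposition along a connected, homologically nontrivial surface meeting $R_\pm$ in essential curves and arcs.

There is a complexity of connected taut sutured manifolds, with values in a well-ordered set, that does not increase on passing to a component of a taut decomposition. It strictly decreases if the manifold is reduced and not a product, and the surface is connected and homologically nontrivial.

**(S3)** [AZ, Theorems 1.1–1.3 and Lemma 3.6] A *facet surface* for a primitive class $z$ is a maximal union $\Sigma$ of disjoint, nonparallel taut surfaces, each of class $z$. Every horizontal surface in a guts component of $M\backslash\Sigma$ is parallel to $R_+$ or $R_-$. Up to isotopy of $M$, the guts depend only on the open face whose cone contains $z$. If that face is top-dimensional, then $H^1(M;\mathbb R)$ restricts to zero on the guts.

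We also use standard facts about incompressible surfaces and characteristic submanifolds, and hyperbolization of Haken manifolds. Two taut surfaces $S,T$ are *compatible* if $x([S]+[T])=x([S])+x([T])$.

## 3. Blocks and books

A *block* is a connected, taut, reduced, atoroidal sutured manifold with annular sutures, other than a product or a solid torus, in which every $\pi_1$-injective annulus with boundary in $R_+\cup R_-$ is parallel into $R_\pm$ or parallel to a suture.

In a block, every component of $R_\pm$ has negative Euler characteristic. By characteristic submanifold theory, a nontrivial element stabilizing two distinct lifts of such components stabilizes a lifted suture joining them.

Call a taut surface $\Sigma$ *refined* if every guts component of $M\backslash\Sigma$ is a block or a solid torus.

**Lemma 3.1.** *Facet surfaces are refined. Any taut surface $\Sigma_1$ can be enlarged to a refined surface $\Sigma$ whose class is a positive combination of the components of $\Sigma_1$. The guts of $\Sigma$ are obtained from those of $\Sigma_1$ by taut decompositions.*

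*Proof.* Let $Y$ be a guts component that is neither a block nor a solid torus. It contains an essential annulus $A$ with both boundary curves in, say, $R_+$. The frontier of a neighborhood of $R_+\cup A$ has the same class and Euler characteristic as $R_+$. Discard its torus components, which bound solid tori. What remains is a horizontal surface $H$.

The side of $H$ containing $A$ is not a product. Neither is the other side. Otherwise $Y$ would be a union of products and solid tori along sutures, and being reduced it would be a solid torus. By (S3), facet surfaces are therefore refined.

In general, let $N$ be the component of $M\backslash\Sigma_1$ containing $Y$. Add to $\Sigma_1$ a copy of $R_+(N)$ in which $R_+(Y)$ is replaced by $H$. This increases the number of non-product complementary regions, so by Haken finiteness the process stops. ∎

Suppose $\Sigma$ is refined and has nonempty guts. Then $N=M\backslash\Sigma$ is a union, along sutures, of three kinds of *pieces*:

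- blocks;
- *pages*, which are products $P\times I$ with $\chi(P)<0$;
- *bindings*, which are sutured solid tori.

To get the bindings, merge the solid torus guts with adjacent annular product pieces. The result is Seifert fibered and $\pi_1$-injective in $M$, so its components are solid tori. We arrange that every suture of a block or page is glued to a binding, and that a binding is a product only if it is adjacent to a block. A *book* is such a union with no blocks.

The lifts of pieces form a tree in $\tilde N$, and each boundary plane of $\tilde N$ meets a subtree of them. This and the definition of a block give the following.

**(B1)** Every essential annulus in $N$, possibly singular, is homotopic into a binding or to a vertical annulus in a page. The stabilizers of the top and bottom planes of a lifted page $P\times I$ intersect in $\pi_1P$.

**(B2)** Let $\xi$ be an endpoint of a lift $\tilde c\subset\tilde\Sigma$ of a closed curve $c\subset\partial N$.

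- If $c$ crosses the sutures essentially, then $\xi$ is a limit point of no piece of $\tilde N$ and of no other boundary plane.
- If $c$ is nonperipheral in $R_\pm$ of a block, then $\xi$ is a limit point of no other piece and of no other boundary plane.
- If $c$ is nonperipheral in a page, then $\xi$ is a limit point only of that page and of its two planes.

**Lemma 3.2.** *Let $\Sigma$ be a facet surface for a class in the interior of $\operatorname{cone}(F)$, where $F$ is top-dimensional and not fibered. Every taut surface $T$ with class in the closed cone can be isotoped off the blocks of $M\backslash\Sigma$.*

*Proof.* Make $T\cap\Sigma$ essential, and let $S$ be $T\oplus\Sigma$ with tori discarded. Then $S$ is taut, with class in the interior of the cone. It is a disjoint union of taut surfaces in a primitive class. So it is contained in a facet surface $\Sigma_S$, if we allow parallel copies. By (S3), it suffices to isotope $T$ off the union $G$ of the blocks of $M\backslash\Sigma_S$.

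The pieces of $T\backslash\Sigma$ with negative Euler characteristic lie in $\Sigma_S$. The rest of $T$ consists of $\pi_1$-injective annuli with boundary on $\Sigma_S$. After a homotopy, $\Sigma_S$ cuts these into annuli that are essential in $M\backslash\Sigma_S$ or lie in $\Sigma_S$. By (B1), $T$ is homotopic to a map missing a neighborhood of $G$.

Now scale the metric by a large constant near $G$, without changing the area of this map. By monotonicity of area, least-area representatives of the components of $T$ miss $G$. By [FHS] they are embedded and pairwise disjoint or equal. (None double covers a one-sided surface, since each is homologically nontrivial.) Homotopic incompressible surfaces are isotopic. ∎

## 4. Two criteria

**Proposition 4.1.** *Let a flow $\psi$ be positively transverse to a taut surface $\Sigma$ with no fiber component. Suppose that:*

1. *orbit segments in $M\backslash\Sigma$ lift to uniform quasigeodesics;*
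2. *no lifted orbit that crosses only finitely many lifts of $\Sigma$ has the same limit point in both directions.*

*Then $\psi$ is quasigeodesic.*

*Proof.* An orbit crosses each lift at most once.

*Segments with at most $k$ crossings are uniform quasigeodesics, with constants depending on $k$.* We induct on $k$. Split a segment at a crossing into two segments with fewer crossings. It suffices to bound the Gromov product of the endpoints at the splitting point. If it were unbounded, we could translate the splitting points into a compact set and pass to a limit. The limit orbit would contradict (2).

*Each forward ray has a limit $\eta_+(p)$, and $\psi_{t_n}(p_n)\to\eta_+(p)$ whenever $p_n\to p$ and $t_n\to\infty$.* If the ray from $p$ crosses infinitely many lifts, the nested half-spaces beyond them shrink to a point, and the claim follows.

Otherwise the ray is quasigeodesic, with some endpoint $\xi$. If the segments from $p_n$ have boundedly many crossings, the previous paragraph applies. If not, consider their first $k_0+1$ crossings after those made by the ray from $p$. These occur at times tending to infinity, so they converge to $\xi$. By finite height, along a subsequence one of the corresponding lifts leaves every compact set. The half-space beyond it converges to $\xi$ and contains $\psi_{t_n}(p_n)$. The same argument works in backward time.

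*The endpoints $\eta_\pm(p)$ are distinct.* A common endpoint would lie on the limit circle of every lift crossed. By finite height there would be finitely many crossings, contradicting (2).

It follows that orbit segments lie uniformly close to the geodesics joining their endpoints. Otherwise take points $p_n$ on segments, farther and farther from these geodesics, and translate so that $p_n\to p$. The endpoints converge to the distinct points $\eta_\pm(p)$, so the geodesics meet a fixed compact set. This is a contradiction.

Finally, a segment with both endpoints in a ball of given radius crosses boundedly many lifts, and so has bounded duration. Covering a neighborhood of a geodesic segment by balls gives a linear bound for duration in terms of distance. ∎

**Proof of Theorem C.** Let $\mathcal T$ be the tree dual to the lifts of $T$, with edges directed by the coorientation. For a lifted tetrahedron $v$ as in (F4), put
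$$A(v)=\eta_-(Q_v),\qquad B(v)=\eta_+(Q_v).$$
Since $\eta_+$ is constant on stable leaves and $\eta_-$ on unstable leaves, $A(v)\times B(v)\subset D(\varphi)$.

Both sets are connected, and neither is a point. Indeed, periodic points are dense, two with a common endpoint are fixed by a common nontrivial element, and no nontrivial element fixes two points of a rectangle.

Say that $v$ is *above* an edge $e$ of $\mathcal T$ if $A(v)$ meets $\Omega_+(e)$, and *below* $e$ otherwise. By the hypothesis,
$$v\text{ above }e\ \Rightarrow\ B(v)\subset\overline{\Omega_+(e)},\qquad v\text{ below }e\ \Rightarrow\ A(v)\subset\overline{\Omega_-(e)}.\tag{4.1}$$
Thus $v$ selects a side of every edge. We check that no two selected sides are disjoint.

- Suppose the positive side of $e$ is disjoint from the negative side of $e'$. Then $\Omega_+(e)\subset\Omega_+(e')$, so being above $e$ implies being above $e'$.
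- Suppose two selected sides of the same sign are disjoint. By (4.1), $\Lambda(e)\cap\Lambda(e')$ contains an arc. The two surface groups are then commensurable, with opposite coorientations. This contradicts tautness.

By (4.1), $v$ never selects a side of very small visual diameter. So all but finitely many selected sides contain a fixed basepoint, and the selected sides determine a vertex $m(v)$ of $\mathcal T$.

The map $m$ is equivariant. If $w$ lies directly above $v$, then $A(v)\subset A(w)$, so the geodesic from $m(v)$ to $m(w)$ is positively directed. On the face between $v$ and $w$, place one sheet for each edge of this geodesic, labelled by that edge. The two stacks of faces at an edge of $\tau$ join the same pair of tetrahedra, so their sheets match, with labels. We obtain a carried surface outside the tubes.

On each tube its boundary curves are essential, because they are carried by a train track whose complementary regions are bigons. If they are meridians, cap them with discs.

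Otherwise they lift to finitely many lines on a lifted tube. The labels of these lines, in cyclic order, form a closed edge path in $\mathcal T$. The stabilizer of the tube fixes a vertex $o$ of the finite subtree covered by this path. Pair each traversal of an edge away from $o$ with the next traversal of the same edge. This pairing is equivariant and non-crossing, and it pairs oppositely cooriented lines. Join paired lines by strips in the tube.

The result is a closed relatively carried surface $T'$. It is almost transverse by (F4), hence taut. Both $[T']$ and $[T]$ measure signed displacement in $\mathcal T$, so they are equal, and $\chi(T')=\chi(T)$.

Each lift of $T'$ has a single label, so its group has finite index in the stabilizer of that edge. Every edge occurs as a label, since $m$ takes values on both of its sides. Comparing Euler characteristics shows that the components of $T'$ and $T$ correspond bijectively, with index one. Hence $T'$ is isotopic to $T$. The coorientations agree because $[T']=[T]$ and $T$ has no null-homologous union of components. ∎

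## 5. Cutting a pseudo-Anosov flow

In this section $\Sigma$ has no fiber component and is transverse to a blowup $\varphi^\sharp$ of a quasigeodesic pseudo-Anosov flow $\varphi$. We identify each lift with its shadow. The frontier lines of a shadow form a locally finite family, since none of them separates two others.

**Lemma 5.1.** *A finite intersection of shadows is empty or an open disc. Suppose a component $N$ of $M\backslash\Sigma$ is a book without product bindings, or a block with a page attached along its sutures. Then the pages of $N$ can be isotoped so that their $I$-fibers are orbit segments.*

*Proof.* Suppose inductively that an intersection $U'$ of shadows is connected, and let $U$ be another shadow. Join two points of $U'\cap U$ by a path in $U'$. Each excursion from $U$ leaves and returns through the same frontier line $l$. By (F5), $l\cap U'$ is connected. So the excursion can be replaced by a path in $U'\cap U$ running alongside $l$. Thus $U'\cap U$ is connected. It is simply connected because each shadow is.

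Let $\tilde\Sigma_1,\tilde\Sigma_2$ be the bottom and top planes of a lifted page $P\times I$. If their shadows were disjoint, $\pi_1P$ would preserve the frontier line of the first that faces the second. This is impossible, since $\pi_1P$ is not cyclic.

The points of $\tilde\Sigma_1$ that flow to $\tilde\Sigma_2$ therefore form a disc. By (B1), it covers an open subsurface of $\Sigma$ with fundamental group $\pi_1P$. Flow a compact core of this subsurface across $N$. The products so obtained are disjoint, and are homotopic, hence isotopic, to the pages. ∎

**Lemma 5.2.** *The points $p\in\tilde\Sigma$ with $\eta_+(p)\in\Lambda(\tilde\Sigma)$ project to finitely many disjoint essential simple closed curves on $\Sigma$. The lifted curve through $p$ has $\eta_+(p)$ as an endpoint. It is the entire intersection of $\tilde\Sigma$ with a periodic stable leaf, and it lies on a single prong or blown annulus. The same holds with time reversed.*

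*Proof.* Let $H$ be the stabilizer of $\tilde\Sigma$. The forward orbit of $p$ is bounded in $\mathbb H^3/H$. Its $\omega$-limit set $K$ there is compact, connected and invariant. It misses $\tilde\Sigma/H$, which the orbit crosses only once. Hence the lifted orbits of $K$ lie over the frontier of the shadow.

By local finiteness, $K$ lies in one properly embedded plane or annulus, the quotient of the orbits over a frontier line. A compact invariant subset of this surface consists of closed orbits and blown annuli. After blowing down, the orbit of $p$ therefore converges to a closed orbit.

So $p$ lies on a stable leaf $L$ preserved by some nontrivial $g\in H$, and $g$ fixes $\eta_+(p)$. The periodic points of $L$ are not in the shadow, because orbits meet $\tilde\Sigma$ at most once. By (F5), the $g$-invariant set $L\cap U(\tilde\Sigma)$ is a single prong or open blown segment. It covers a closed leaf of the stable foliation of $\Sigma$.

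The periodic orbits that arise lie over frontier lines, and lie uniformly close to $\tilde\Sigma$ by quasigeodesity. By local finiteness there are finitely many modulo $H$. ∎

By a *separatrix* of a closed orbit we mean an adjacent half-leaf or blown annulus, followed until it meets $\Sigma$.

**Lemma 5.3.** *Suppose $\varphi$ has no perfect fits and $M\backslash\Sigma$ is a book without product bindings. After isotopy, each binding $V$ contains exactly one closed orbit. Its separatrices are annuli ending on the cores of the components of $R_\pm(V)$, one for each component. The separatrices cut $M\backslash\Sigma$ into open pages, in which every orbit runs from bottom to top.*

*Proof.* Make the pages flow products by Lemma 5.1. Consider an orbit that enters $\tilde V$ through a strip $\tilde A\subset\tilde\Sigma$ and never leaves. It converges to an endpoint of the core of $\tilde V$, which lies in $\Lambda(\tilde\Sigma)$. By (F3), only one periodic stable leaf is associated with this core. By Lemma 5.2, the points of $\tilde A$ that never leave form at most one line.

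There is at least one such line. Otherwise the two pages adjacent to $\tilde A$ would flow to the same plane, and $V$ would be a product. The same argument applies to $R_+(V)$.

All periodic orbits in $\tilde V$ are vertices of one blown-up tree. No vertex of this tree crosses $\Sigma$, since each has intersection number zero with it. Suppose two vertices lie in $\tilde V$. A segment of the path between them crosses some lift of $\Sigma$, by minimality of the blowup. The path ends on the side where it began, so a second segment crosses the same lift. This contradicts (F5).

So $V$ contains one closed orbit. Each of its separatrices leaves $\tilde V$: a prong moves arbitrarily far from the core, and a blown annulus leads to another vertex. The separatrices therefore end exactly on the curves found above. All other orbits entering $V$ leave it. ∎

**Definition.** A *semiflow* on a block $G$ is an oriented one-dimensional foliation that enters transversely through $R_-$, leaves transversely through $R_+$, and is a product on the sutures. It is *tame* if:

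- **(T1)** orbit segments lift to uniform quasigeodesics in $\tilde G$;
- **(T2)** there is a finite union $\mathfrak s\subset\operatorname{int}R_-$ of disjoint essential simple closed curves with the following property. If the forward orbit of a point $p$ in a lift $\tilde R_-$ converges to $\xi\in\Lambda(\tilde R_-)$, then $p$ lies on a lift of a curve of $\mathfrak s$ ending at $\xi$. The time-reversed statement holds for some $\mathfrak u\subset\operatorname{int}R_+$.

These conditions are intrinsic to $G$. When $G$ is a block of $M\backslash\Sigma$, its group is quasiconvex in $\pi_1M$, so they may be read in $\mathbb H^3$.

## 6. The gluing theorem

**Theorem 6.1.** *Let $\Sigma\subset M$ be a refined taut surface with nonempty guts, and suppose each block has a tame semiflow. Then there is a quasigeodesic pseudo-Anosov flow $\varphi$ on $M$ with the following property. A taut surface $T$ is almost transverse to $\varphi$ up to isotopy whenever:*

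- *$T$ is compatible with $\Sigma$ and has no fiber component;*
- *$T$ is disjoint from the blocks;*
- *$[T]$ vanishes on the cores of the solid torus guts.*

Write $N=M-\Sigma\times(-1,1)$. Let $E$ be the closure of the complement in $M$ of the blocks. Call the pages and bindings of $N$ *old*. Below, $T\subset E$ is any surface as in the theorem. No construction depends on $T$.

### Step 1. An auxiliary manifold

For each block $G$ we build a sutured manifold $Z_G$ with the same sutured boundary.

Choose a connected surface $P$ of positive genus with one boundary component for each suture of $G$. If there are no sutures, let $P$ be empty. Form closed surfaces $\Sigma'_\pm=R_\pm(G)\cup P$.

For each suture take a solid torus with four longitudinal sutures. Attach $R_-\times I$, $P\times I$ and $R_+\times I$ to three of them, in this order, and leave the fourth free. The result has incoming boundary $R_-\sqcup\Sigma'_+$ and outgoing boundary $\Sigma'_-\sqcup R_+$.

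Next we join $\Sigma'_-$ to $\Sigma'_+$ by a book $B_G$. These surfaces have equal Euler characteristic. Choose pants decompositions of both, and join the pants in pairs by products so that the union is connected. Fill each remaining boundary torus with a solid torus whose meridian meets each suture twice. This completes $Z_G$.

Let $Z$ be the union of the $Z_G$, and $\Sigma'$ the union of all the $\Sigma'_\pm$. Put
$$M^*=E\cup Z,\qquad \Sigma^*=\Sigma\cup\Sigma',\qquad N^*=M^*\backslash\Sigma^*.$$
Then $N^*$ is a book, so it is taut and $M^*$ is Haken. It has no product bindings, since each old binding adjacent to a block has gained sutures. The pieces of $E\backslash\Sigma$ are homotopy equivalent to sub-books of $N^*$. So each component of $E$ is $\pi_1$-injective in $M^*$.

We choose the pants decompositions so that no essential annulus in $X=M^*-\bigcup B_G$ joins two pants curves. This is possible because $X$ does not depend on the choice. In a product component of $X$, take decompositions with no common curve. In any other component, each boundary surface contains an essential curve that can be isotoped off the characteristic submanifold. Take pants curves that all cross it.

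Then $M^*$ is atoroidal. Indeed, books are atoroidal, so an essential torus in minimal position would be a cycle of essential annuli in $N^*$. If it met $\Sigma'$, it would do so in pants curves by (B1), contrary to our choice. Otherwise, by (B1), its annuli would correspond to essential annuli in $N$, and would give a $\pi_1$-injective torus in $M$. Hence $M^*$ is hyperbolic.

### Step 2. A flow on $M^*$ without perfect fits

Orient the cores of the bindings of $N^*$ so that lifts with a common axis point the same way. This is possible because no element of $\pi_1M^*$ reverses an axis. Define a flow $\psi^*$ as the product flow on each page, and as the suspension of a standard saddle around the oriented core in each binding.

An orbit with finitely many crossings runs from the initial point of a lifted core to the terminal point of a lifted core. These points differ by our choice of orientations. By Proposition 4.1, $\psi^*$ is quasigeodesic. Let $\varphi^*$ be the pseudo-Anosov flow given by (F1).

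Suppose both $(a,b)$ and $(b,a)$ lie in $D(\psi^*)$. If either orbit crossed infinitely many lifts of $\Sigma^*$, then by finite height some limit circle would separate $a$ from $b$, and the other orbit would cross that lift negatively. So both have finitely many crossings. Then $b$ is both an initial and a terminal point of lifted cores, which is impossible. By (F3), $\varphi^*$ has no perfect fits.

**Claim 1.** *Both $\Sigma^*$ and $T$ are almost transverse to $\varphi^*$ up to isotopy.*

The class $[T]$ vanishes on the core of every binding of $N^*$. So the intersection number of $T$ with a $\psi^*$-segment in $N^*$ is bounded. For large $k$, the class $[T]+k[\Sigma^*]$ is therefore bounded below on all $\psi^*$-segments. Since $D(\varphi^*)\subset D(\psi^*)$, both this class and $[\Sigma^*]$ lie in $C_{\varphi^*}$.

Remove the trivial curves of $T\cap(\Sigma\times\{\pm1\})$. The balls used miss the blocks, because the blocks are $\pi_1$-injective and disjoint from $T$. Let $S$ be $T\oplus(\Sigma\times\{\pm1\})$ with tori discarded. By compatibility, $S$ is taut in $M$.

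The surface $S$ contains $R_\pm(G)$ for every block $G$, so the blocks are cut off from $M\backslash S$ by product annuli. Replace each $G$ by $Z_G$ cut along two copies of $\Sigma'$. By (S1), $S\cup2\Sigma'$ is taut in $M^*$. Hence
$$x_{M^*}([T]+2[\Sigma^*])=-\chi(T)-2\chi(\Sigma^*).$$
So $T$ is taut in $M^*$, and the norm is linear on the cone spanned by $[T]$ and $[\Sigma^*]$. Now $C_{\varphi^*}$ is the cone over a face and contains $[T]+k[\Sigma^*]$. It therefore contains $[T]$. Claim 1 follows from (F3).

### Step 3. Putting the blocks back

Make $\Sigma^*$ transverse to a blowup $\varphi^\sharp$ of $\varphi^*$, and apply Lemma 5.3. Let $\mathcal S,\mathcal U\subset\Sigma$ be the multicurves where the stable and unstable separatrices end.

The components of $\Sigma-\mathcal S$ are the bottoms of the old pages and open copies of the components of the surfaces $R_-(G)$. Call the union of the latter $R_-$. Likewise $\Sigma-\mathcal U$ consists of the tops of the old pages and a surface $R_+$. The flow gives a homeomorphism $f$ from the bottoms of the old pages to their tops.

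Let $E_0$ be the closed union of $\Sigma$, the old pages, and the separatrices ending on $\Sigma$. Up to isotopy, $E$ is a regular neighborhood of $E_0$, and $M^*$ cut along $E_0$ is $Z$.

In this copy of $Z$, each suture is an annulus made of a stable separatrix, a cover of a closed orbit, and an unstable separatrix. Its flow is orbit equivalent to $\pm\partial_\theta+u^2\partial_u$ on $S^1\times[-1,1]$.

To each suture of each block $G$, attach a *collar* $S^1\times[-1,1]\times[0,1]$ carrying the field
$$\pm\partial_\theta+(u^2+t)\,\partial_u,\qquad t\in[0,1].$$
At $t=1$ this is a product flow, and we glue that side to the suture. Call the enlarged block $G^+$.

Glue $G^+$ to $E_0$ in place of $Z_G$, matching orbits along $t=0$. Any twisting along a suture can be absorbed into $R_+$, so we can use the original isotopy class of gluing. We recover $M$, with a flow $\psi$ positively transverse to $\Sigma$.

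An orbit segment in $N$ stays in one block, one collar, or the closure of one old page. In the last two cases, a long segment winds monotonically around the core of a binding. With (T1), this gives condition (1) of Proposition 4.1.

We are still free to change the gluing by compactly supported isotopies of $R_-$ and $R_+$. We use this freedom to obtain condition (2).

### Step 4. Preventing backtracking

For an essential simple closed curve $c$ on $\Sigma$, define isotopy classes $c_0=c$ and $c_{i+1}=f(c_i)$, for as long as $c_i$ is nonperipheral in the bottom of an old page. By finite height, this stops at some $c_j$. There are three types:

- **(a)** $c_j$ cannot be isotoped off $\mathcal S$;
- **(b)** $c_j$ is nonperipheral in $R_-$;
- **(c)** $c_j$ is parallel to a curve $s\in\mathcal S$.

Let $\mathfrak s,\mathfrak u$ be the curves of (T2), taken over all blocks. Let $\mathcal C$ consist of the curves of $\mathcal U$ and one curve from each nonperipheral isotopy class in $\mathfrak u$.

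**Claim 2.** *The curves of $\mathcal C-\mathcal U$ can be realized disjointly in $R_+$ so that the following holds for every $c\in\mathcal C$ of type (b) or (c). The map $f^j$ is defined on all of $c$. In type (b), $f^j(c)\subset R_-$, and in type (c), $f^j(c)=s$. Moreover, a curve of $\mathcal U$ of type (c) lies on a blown annulus.*

We work in $\tilde M^*$. There $R_-$ consists of bottoms of pages and $R_+$ of tops of pages. Let $g$ generate the stabilizer of a lift $\tilde c$. If $g$ is nonperipheral in a page with bottom in $\tilde\Sigma$, then every nonempty connected $g$-invariant subset of $\tilde\Sigma$ meets the bottom of that page. This is because none of the complementary half-planes is $g$-invariant.

First let $c\in\mathcal U$. Then $\tilde c$ is a prong or blown segment of a periodic unstable leaf. If $c$ is nonperipheral in the next page, then $\tilde c$ meets the shadow of the top plane of that page. By (F5) and $g$-invariance, it lies entirely in that shadow. By induction $f^j$ is defined on $c$, and in type (b) its image lies in $R_-$.

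In type (c), the periodic orbits at the start of $\tilde c$ and at the end of $\tilde s$ are vertices of one blown-up tree, by (F3). They lie on opposite sides of the plane containing $\tilde s$, so some blown segment of the tree crosses that plane. This segment belongs to both the stable and the unstable leaf, and no vertex lies in the shadow. By (F5), it equals both $\tilde s$ and $f^j(\tilde c)$.

Next let $c\notin\mathcal U$ have type (c). Apply the first part of the same argument to $s$, with time reversed. It shows that $f^{-j}(s)$ is a curve in $R_+$, and we take this curve for $c$.

Finally let $c\notin\mathcal U$ have type (b). Consider the points of $\tilde R_+$ that pass through the $j$ successive $g$-invariant pages and arrive in $\tilde R_-$. This set is an intersection of shadows. By Lemma 5.1 and the observation above, applied one page at a time, it is a nonempty $g$-invariant disc. It covers an open $\pi_1$-injective subsurface of $R_+$, in which we realize $c$.

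Any two of these subsurfaces are equal or disjoint, and they miss the curves of type (c), because their points have different itineraries. So all the curves can be chosen disjoint. This proves Claim 2.

**The gluing along $R_-$.** The curves $f^j(c)$ of type (b) are pairwise disjoint, since $f$ is injective and $\mathcal C$ misses its image. Glue along $R_-$ so that each is disjoint from the curves of $\mathfrak s$ parallel to it.

**Thin annuli.** Choose disjoint annular neighborhoods $A_c$ of the curves $c\in\mathcal C$. In type (a) there is no further condition. In types (b) and (c), require that $f^j$ be defined on $A_c$, and impose the following.

- In type (b), $f^j(A_c)$ lies in $R_-$ and misses the curves of $\mathfrak s$ parallel to it.
- In type (c), each side of $s$ belongs to a collar or an old page. Orbits on that side near $s$ pass the closed orbit and leave near a curve $u\in\mathcal U$. On a collar side, require that the corresponding half of $f^j(A_c-c)$ lie in the bottom of the collar. On a page side, require that it flow alongside the separatrices into $A_u-u$.

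The relation "$c$ leads to $u$" has no cycles, by finite height. So we can choose each $A_u$ before the annuli that depend on it.

**The gluing along $R_+$.** Glue along $R_+$ so that each nonperipheral curve of $\mathfrak u$ lies in the corresponding $A_c-c$. At each end of $R_+$, adjacent to a curve $u\in\mathcal U$, push the top of the collar and all parallel curves of $\mathfrak u$ into $A_u-u$.

**Claim 3.** *With these gluings, $\psi$ is quasigeodesic.*

Suppose a lifted orbit with finitely many crossings has both endpoints equal to $\xi$. It has at least one crossing, and $\xi$ lies on the limit circle of every lift it crosses.

Before its first crossing $p$, the orbit lies on an unstable separatrix or in a block. In the second case (T2) applies. In either case $p$ lies in a lift $\tilde A_c$ with an endpoint at $\xi$, for some $c\in\mathcal C$. We follow the orbit forward.

In type (a), (B2) shows that the orbit can cross only the planes containing $\tilde c_0,\dots,\tilde c_j$. No block or binding in the regions immediately above these planes has $\xi$ as a limit point. So the orbit cannot converge to $\xi$.

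In type (b), the orbit reaches $\tilde R_-$ away from the lifts of $\mathfrak s$ that end at $\xi$. By (B2) it crosses no further plane. So it stays in the block and converges to $\xi$, contradicting (T2).

In type (c) with $p\in\tilde c$, we have $c\in\mathcal U$, and the orbit lies on a blown annulus. Its endpoints are then distinct.

In type (c) with $p\notin\tilde c$, the orbit goes on to cross $\Sigma$ in some $\tilde A_u-\tilde u$ ending at $\xi$, and we repeat the argument. There are only finitely many crossings, so we reach a contradiction. Proposition 4.1 now gives Claim 3.

### Step 5. The surfaces $T$

Let $\varphi$ be obtained from $\psi$ by (F1). By Theorem C, it suffices to show that no $\psi$-orbit runs from $\Omega_+(\tilde T)$ to $\Omega_-(\tilde T)$.

First work in $\tilde M^*$. By Claim 1, $T$ is isotopic to a surface transverse to some blowup of $\varphi^*$. The isotopy and the blowdown maps move points a bounded distance. So there is $C$ such that a $\varphi^\sharp$-segment has nonnegative intersection number with any lift of $T$ at distance more than $C$ from both its endpoints.

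After increasing $C$ slightly, no distance condition is needed at an endpoint lying on $\Sigma'$. To see this, perturb the segment onto a periodic orbit, and extend it past the lift of $\Sigma'$ containing that endpoint. A lift of $T$ that meets the segment is disjoint from that plane. So the extension misses this lift of $T$ and moves arbitrarily far from it.

Now suppose a $\psi$-orbit in $\tilde M$ runs from $\Omega_+(\tilde T)$ to $\Omega_-(\tilde T)$. It has a segment $\alpha$ with intersection number $-1$ with $\tilde T$, whose endpoints are as far from $\tilde T$ as we like.

Push each passage of $\alpha$ through an enlarged block $G^+$ out of the neighborhood $E$ of $E_0$. This divides $\alpha$ into arcs in blocks, which miss $T$, and arcs in $E$. Each arc in $E$ comes from a $\varphi^\sharp$-segment in $E_0$. Where that segment ends on $R_\pm$, continue it in $M^*$ through the page $R_\pm\times I$ to $\Sigma'$. Since $Z$ misses $T$, the extended segment has the same intersection numbers as the arc.

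The universal cover $\tilde E$ of a component of $E$ embeds properly in $\tilde M^*$. So each arc has nonnegative intersection number with every lift of $T$ in $\tilde E$, except possibly lifts within a bounded distance of an endpoint of $\alpha$. Those lifts do not map to $\tilde T$. Summing over the arcs, and over the lifts that do map to $\tilde T$, gives $\alpha\cdot\tilde T\ge0$. This contradiction proves Theorem 6.1. ∎

## 7. The induction and the proof of Theorem A

**Theorem 7.1.** *Every block has a tame semiflow.*

*Proof.* We induct on the complexity of (S2). Let $G$ be a block, and assume the result for all blocks of smaller complexity. By (S2) there is a taut decomposition of $G$ along a surface $S$, such that every component of the result $G_1$ has smaller complexity. Push any curves of $\partial S$ lying in sutures into $R_+$.

Attach a page $P\times I$ to all the sutures of $G$, with $P$ connected and of large genus. If there are no sutures, attach nothing. Call the result $N'$.

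The curves $\partial S$ have algebraic intersection zero with the union of the sutures. So $S$ extends across the page, by vertical bands over disjoint essential arcs, to a cooriented surface $S'\subset N'$ with essential boundary curves. Decomposing $N'$ along $S'$ gives $G_1$ with products attached along product discs. The result is taut and has the same guts as $G_1$.

Let $\bar N'$ be $N'$ with its orientation reversed and $R_\pm$ interchanged. Let $\bar S'\subset\bar N'$ be $S'$ with its coorientation reversed. Form
$$M'=N'\cup(\partial N'\times I)\cup_\theta\bar N'.$$
On each component of $\partial N'$, take $\theta$ to be a hyperelliptic involution composed with a high power of a pseudo-Anosov map in the Torelli group. Then $\theta$ acts by $-1$ on homology. It sends no essential curve of $P\times\partial I$ to a curve isotopic into $P\times\partial I$. By (B1), $M'$ is atoroidal, hence hyperbolic.

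The multicurves $\partial S'$ and $\partial\bar S'$ are homologous in $\partial N'\times I$. Write them as the zero sets of homotopic maps $\partial N'\to\mathbb R/\mathbb Z$. By adding a large integer multiple of the time parameter, choose a homotopy that is strictly increasing in time. Its zero set joins the two multicurves and is transverse to the $I$-fibers. Together with $S'$ and $\bar S'$, it forms a closed surface $\Sigma_0$.

Let $T=\partial N'\times\{1/2\}$. It is taut and has no fiber component. Put $\Sigma_1=\Sigma_0\oplus(\partial N'\times\partial I)$. By (S1), $\Sigma_1$ is taut, and its guts are those of $G_1$ and their mirror images. These are disjoint from $T$. For the same reason $\Sigma_1\oplus T$ is taut, so $T$ and $\Sigma_1$ are compatible.

Refine $\Sigma_1$ to $\Sigma$ by Lemma 3.1, treating mirror images symmetrically. Then $T$ is compatible with $\Sigma$ and disjoint from its guts. Each block of $M'\backslash\Sigma$ has smaller complexity than $G$, or is the mirror image of such a block. So each has a tame semiflow.

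By Theorem 6.1, $T$ is almost transverse to a quasigeodesic pseudo-Anosov flow on $M'$. If the guts are empty, then $\Sigma$ is a union of fibers, and we use the suspension flow and (F3) instead.

Restrict the blown-up flow to $N'$. By Lemma 5.1 we may take $P\times I$ to be a flow product. Removing it leaves a semiflow on $G$. Condition (T1) holds because the flow on $M'$ is quasigeodesic.

For (T2), take those curves of Lemma 5.2 that flow to a closed orbit in $N'$. Their orbits never leave $N'$, so the curves miss the flow product and lie in $\operatorname{int}R_-(G)$. The same holds in backward time. ∎

**Proof of Theorem A.** If $F$ is fibered, use Fried's suspension flow and (F3).

Otherwise, let $\Sigma$ be a facet surface for a primitive class in the interior of $\operatorname{cone}(F)$. It has nonempty guts, and it is refined by Lemma 3.1. Its blocks have tame semiflows by Theorem 7.1. Let $\varphi$ be the flow of Theorem 6.1.

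Let $T$ be taut with class in $\operatorname{cone}(F)$. It is compatible with $\Sigma$. The classes of its components also lie in $\operatorname{cone}(F)$, so none of them is a fiber. By Lemma 3.2, $T$ can be isotoped off the blocks. By (S3), $[T]$ vanishes on the solid torus guts. Hence $T$ is almost transverse to $\varphi$ up to isotopy.

Every nonzero integral class has a taut representative, so $\operatorname{cone}(F)\subset C_\varphi$. By (F2) the norm is linear on $C_\varphi$. Since $F$ is top-dimensional, equality follows. The remaining implication in (2) is part of (F2). ∎

Corollary B follows from Theorem A and (F4), since the norm ball has finitely many top-dimensional faces and their cones cover $H_2(M;\mathbb R)$.
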